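# Large-data scattering and global attraction for the cubic Klein–Gordon equation with generic coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a generic non-trapping, asymptotically Euclidean metric on $\mathbb R^3$, every finite-energy solution of the real defocusing cubic Klein–Gordon equation scatters. For a generic Schwartz potential, every finite-energy solution converges to a stationary solution. No smallness, symmetry or repulsivity is assumed. Both results follow from a rigidity theorem, valid for either sign of the nonlinearity: for generic coefficients, a localized solution that does not radiate is stationary.

## 1. Introduction

Let $\mathcal S$ be the space of real Schwartz functions on $\mathbb R^3$. Let $\mathcal G$ be the set of non-trapping metrics $g$ on $\mathbb R^3$ with $g_{ij}-\delta_{ij}\in\mathcal S$. These are scattering metrics, and $\mathcal G$ is open in the Schwartz topology. We study real solutions of
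$$\partial_t^2u-\Delta_gu+u+Vu+\kappa u^3=0,\qquad g\in\mathcal G,\quad V\in\mathcal S,\quad \kappa=\pm1, \tag{1}$$
with $\vec u=(u,\partial_tu)$ continuous in $\mathcal E=H^1\times L^2$. If $\kappa=1$, all solutions are global and bounded in $\mathcal E$, by conservation of energy.

### Previous results

*Scattering.* For $g=\delta$ and $V=0$, defocusing solutions scatter (Morawetz–Strauss, Brenner, Ginibre–Velo [1]). On non-trapping scattering manifolds, Zhang and Zheng [2] proved global Strichartz estimates and scattering for small data.

Large-data proofs rely on Morawetz inequalities, which the non-trapping condition does not provide. For the related quintic Schrödinger and wave equations, scattering is known for small perturbations of the flat metric [3] and outside special obstacles. Lafontaine and Laurent [4] treat waves outside two convex obstacles, and reduce a general case to the open problem of excluding solutions with precompact trajectory.

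*Potentials.* A potential can create time-periodic linear solutions. The nonlinearity damps them at small amplitude, under Fermi golden rule conditions (Sigal, Soffer–Weinstein, Bambusi–Cuccagna, Lei–Liu–Yang [5]).

Komech conjectured that for generic equations all finite-energy solutions converge to stationary states, or to their analogues under symmetry [6]. For Klein–Gordon equations this is known for models such as point and mean-field nonlinearities [6]. For power nonlinearities, Tao [7] constructed a compact attractor for radial high-dimensional Schrödinger equations, without identifying it. Jia, Liu and Xu [8] proved convergence to stationary states for the radial massless quintic wave equation.

### New results

**Theorem 1 (scattering).** Let $\kappa=1$ and $V=0$. For $g$ in a dense $G_\delta$ subset of $\mathcal G$, every finite-energy solution of (1) scatters. That is, there are solutions $u_\pm$ of $(\partial_t^2-\Delta_g+1)u_\pm=0$ with $\|\vec u(t)-\vec u_\pm(t)\|_{\mathcal E}\to0$ as $t\to\pm\infty$.

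**Theorem 2 (global attraction).** Let $\kappa=1$, and let $g\in\mathcal G$ be Euclidean outside a compact set, for example $g=\delta$. For $V$ in a dense $G_\delta$ subset of $\mathcal S$, equation (1) has finitely many stationary solutions in $H^1$. For every finite-energy solution there are stationary solutions $Q_\pm$ such that, as $t\to\pm\infty$,
$$\vec u(t)\rightharpoonup(Q_\pm,0)\ \text{ in }\mathcal E,\qquad \|u(t)-Q_\pm\|_{L^p(\mathbb R^3)}\to0\quad(2<p<6).$$

Put $U=u-i\langle D\rangle^{-1}\partial_tu$, where $\langle D\rangle=(1-\Delta)^{1/2}$ is the flat operator. A global solution that is bounded in $\mathcal E$ is *non-radiating* if $e^{-it\langle D\rangle}U(t)\rightharpoonup0$ as $t\to\pm\infty$. It is *localized* if in addition $\sup_t\|u(t)\|_{L^4(|x|>r)}\to0$ as $r\to\infty$. Every global solution with precompact trajectory in $\mathcal E$ is localized.

**Theorem 3 (rigidity).** Let $\kappa=\pm1$. For a dense $G_\delta$ set of coefficients in either of the two families above, every localized solution is stationary. In particular, there are no nonconstant periodic or almost periodic finite-energy solutions, of any amplitude.

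The results concern generic coefficients, together with an explicit dense family constructed in Section 5. I do not decide whether Theorem 1 holds for every $g\in\mathcal G$. Theorem 2 establishes Komech's conjecture for (1) in the weak and $L^p$ topologies. It does not assert convergence of the local energy.

### Method

We place a faint cloud of very small scatterers near infinity. A non-radiating solution would have to cancel the waves emitted by each scatterer. We show that at very high angular momentum, neither the interior region nor the nonlinearity can do so. Hence the high time-frequencies of $u$ decay faster than every exponential in $|x|$. Since cubing triples the bandwidth, the same then holds for all nonzero frequencies, and unique continuation finishes the proof.

Several ideas are borrowed:

- The bandwidth argument is an approximate form of the Titchmarsh argument of Komech and Komech [6].
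- Section 3 uses the incoming/outgoing decomposition of Enss, in the spirit of Tao's work on attractors.
- The weights in Section 5 are of Froese–Herbst type, and the cloud was suggested by the theorem that corners always scatter [9].
- The passage from non-trapping to analyticity in time follows the strategy of Joly–Laurent and Laurent–Loyola [10].

### Quoted results

Write $\Box=\partial_t^2-\Delta$, $\Box_g=\partial_t^2-\Delta_g$ and $\partial=\nabla_{t,x}$. Besides standard Fourier analysis and Bessel asymptotics, we use the following results for $g\in\mathcal G$.

**(A)** [1] For $g=\delta$, $V=0$, $\kappa=1$, every finite-energy solution scatters in $\mathcal E$.

**(B)** [2, Theorem 1.1, with $\theta=0$ and $\theta=2/7$] For $(q,p)=(4,12)$ or $(5/2,20/3)$, and any interval $I\ni t_0$,
$$\|w\|_{L^q_IL^p}\lesssim\|\vec w(t_0)\|_{\mathcal E}+\|(\Box_g+1)w\|_{L^1_IL^2}.$$

**(C)** [11] For any interval $I\ni t_0$,
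$$\|\langle x\rangle^{-1}\partial w\|_{L^2_IL^2}\lesssim\|\partial w(t_0)\|_2+\|\Box_gw\|_{L^1_IL^2}.$$

**(D)** [12] If $W$ is smooth, and analytic in $t$, then solutions of $(\Box_g+W)v=0$ have local unique continuation across every non-characteristic hypersurface.

If $w$ is supported in $\{|x|\le r\}$, with $r\ge1$, then (C) gives
$$\sup_t\|\partial w(t)\|_2\lesssim r^2b,\qquad b=\sup_t\int_t^{t+1}\|\Box_gw\|_2 . \tag{2}$$
Indeed, let $e$ be the energy norm at time $t_0$. The energy inequality and (C) on $[t_0,t_0+T]$ give $T^{1/2}r^{-1}(e-CTb)\lesssim e+Tb$. Take $T$ to be a large multiple of $r^2$.

## 2. Limits at infinite time

A sequence of solutions bounded in $L^\infty_t\mathcal E$, with locally convergent coefficients, has a subsequence that converges weakly in $\mathcal E$ at every time and strongly in $C_{\rm loc}L^p_{\rm loc}$ for $p<6$. The limit solves the limiting equation. It is continuous in $\mathcal E$ because its cube lies in $L^\infty_tL^2$. Limits of solutions are understood in this sense. We also use the standard inequality
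$$\|f\|_p\lesssim\sup_x\|f\|_{L^2(B(x,1))}^{\theta}\|f\|_{H^1}^{1-\theta},\qquad 2<p<6,\quad\theta=\theta(p)>0. \tag{3}$$

**Lemma 4.** Let $\kappa=1$, let $u$ be a finite-energy solution, and let $t_n\to+\infty$. If $|x_n|\to\infty$, then $\vec u(t_n,x_n+\cdot)\rightharpoonup0$. Every limit of $u(t_n+\cdot,\cdot)$ is localized.

*Proof.* The function
$$F:=(\Box+1)u=(\Delta_g-\Delta-V)u-\kappa u^3$$
is bounded in $W^{-1,1}$, and $\partial_tU=i\langle D\rangle U-i\langle D\rangle^{-1}F$. For Schwartz $\phi$, the free wave $e^{it\langle D\rangle}\phi$ is $O(\langle t\rangle^{-3/2})$ in $W^{1,\infty}$. So for $s,s'$ of the same sign, uniformly in $t_0$ and $x_0$,
$$\big|\big\langle e^{-is\langle D\rangle}U(t_0+s)-e^{-is'\langle D\rangle}U(t_0+s'),\,\phi(\cdot-x_0)\big\rangle\big|\le C_\phi\min(|s|,|s'|)^{-1/2}. \tag{4}$$
In particular $e^{-it\langle D\rangle}U(t)$ has a weak limit $U_+$ as $t\to+\infty$.

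Take $t_0=t_n$, and either $s'=-t_n$ or $s'\to+\infty$. The second term in (4) becomes $e^{it_n\langle D\rangle}U(0)$ or $e^{it_n\langle D\rangle}U_+$. Both tend weakly to zero, uniformly under translations. Thus every limit of $u(t_n+\cdot,x_n+\cdot)$ is non-radiating, for any sequence $x_n$.

If $|x_n|\to\infty$, the limit solves the flat equation. By (A) it scatters, necessarily to zero, so it vanishes.

Now let $w$ be a limit with $x_n=0$. Apply (4) to $w$ with $s'\to\pm\infty$. This shows that every limit of space-time translates of $w$ is non-radiating. As before, it vanishes if the spatial translations tend to infinity. By (3), $w$ is localized. ∎

## 3. Smoothness and decay of localized solutions

**Proposition 5.** A localized solution is smooth, and for all $i,\alpha$,
$$|\partial_t^i\partial_x^\alpha u(t,x)|\le C_{i,\alpha}\langle x\rangle^{-7/5-|\alpha|}. \tag{5}$$

*Proof.* **Step 1: the interior is invisible from far away.** Since $u$ is non-radiating, we have weakly, for both signs,
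$$U(t)=-i\int_0^{\pm\infty}e^{i\tau\langle D\rangle}\langle D\rangle^{-1}F(t-\tau)\,d\tau .$$
Split each Littlewood–Paley projection as $P_N=\sum_aP_{N,a}$, using a fixed finite family of narrow angular sectors. Let $\chi_\rho=\chi(\cdot/\rho)$ be a smooth cutoff that vanishes on $|x|\le\rho$ and equals one on $|x|\ge2\rho$. Fix a small $\sigma>0$. For $r\ge100$ and $N\ge r^{-1+\sigma}$, put
$$\rho(\tau)=\frac{r+\min(1,N)|\tau|}{100}.$$
We claim that on $|x|\ge r$,
$$|\partial^\alpha_x P_Nu(t)|\le\sum_a\int_{\mathbb R}\Big|e^{i\tau\langle D\rangle}\langle D\rangle^{-1}P_{N,a}\partial^\alpha_x\big(\chi_{\rho(\tau)}u(t-\tau)\big)^3\Big|\,d\tau+\mathrm{Err}, \tag{6}$$
where $\|\mathrm{Err}\|_{L^p(|x|\ge r)}\lesssim_K\langle N\rangle^{|\alpha|+3}r^{-K}$ for all $K$ and all $p\ge2$.

Given $x$ and $a$, use the half-line of $\tau$ on which $\tau\,x\cdot\xi\ge-\frac12|\tau||x||\xi|$ throughout the sector. For $|y|\le2\rho(\tau)$, the phase $(x-y)\cdot\xi+\tau\langle\xi\rangle$ has gradient $\gtrsim|x|+\rho(\tau)$. Each integration by parts in $\xi$ gains a factor $(N(|x|+\rho(\tau)))^{-1}$. So $(1-\chi_{\rho}^3)F$ contributes only to the error. The linear part of $\chi_\rho^3F$ is $O(\rho^{-K})$ in $H^{-1}$, and also contributes only to the error. This proves (6).

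The standard flat $L^1\to L^\infty$ bounds for $e^{i\tau\langle D\rangle}P_{N,a}$ are $N^3\langle N^2\tau\rangle^{-3/2}$ for $N\le1$, and $N^2|\tau|^{-1}\langle\tau/N\rangle^{-1/2}$ for $N\ge1$. Interpolating with $L^2$ gives
$$\int\big\|e^{i\tau\langle D\rangle}\langle D\rangle^{-1}P_{N,a}\big\|_{L^{7/6}\to L^7}\,d\tau\lesssim\max(N^{1/7},N^{5/7}).$$
Frequencies $N<r^{-1+\sigma}$ are handled by Bernstein's inequality and the $L^2$ bound. Thus, for any fixed $A$ and $\epsilon>0$,
$$\|\partial^\alpha_x P_{\le r^A}u(t)\|_{L^7(|x|>r)}\lesssim r^{-15/14-|\alpha|+\epsilon}+\sup_{t',\ \rho\ge r/100}\|\partial_x^\alpha(\chi_\rho u(t'))^3\|_{W^{1,7/6}}. \tag{7}$$

**Step 2: initial decay.** Let $\mu(r)=\sup_t\|u(t)\|_{L^{28/5}(|x|>r)}$, which tends to zero. For $\alpha=0$, the last term in (7) is $\lesssim\mu(r/100)^2$ by Hölder's inequality. We also have
$$\|f\|_{28/5}\le\|f\|_2^{1/10}\|f\|_7^{9/10},\qquad \|P_{>r^A}u\|_{28/5}\lesssim r^{-A/28}.$$
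Hence $\mu(r)\lesssim r^{-9/10}+\mu(r/100)^{9/5}$. Since $\mu\to0$, iteration gives $\mu(r)\lesssim r^{-9/10}$.

Insert this in (7), and use $\|P_{>r^A}u\|_7\lesssim r^{-A/7}\|u\|_{12}^{6/7}$. We get
$$\|u(t)\|_{L^7(|x|>r)}\lesssim r^{-15/14+\epsilon}(1+\|u(t)\|_{12}). \tag{8}$$
Since $Vu$ and $u^3$ are bounded in $L^2$, (B) bounds $\|u\|_{L^4_tL^{12}}$ uniformly on unit time intervals.

**Step 3: regularity.** Suppose $u\in L^\infty_tH^s$ with $s\ge1$. The fractional product rule, Sobolev embedding and (8) give
$$\|(\chi_\rho u)^3\|_{H^{s-6/7}}\lesssim\|\chi_\rho u\|_7^2\,\|\chi_\rho u\|_{W^{s-6/7,14/3}}\lesssim\rho^{-2}(1+\|u\|_{12})^2.$$
The same bound holds for $u^3$ without the factor $\rho^{-2}$. For large $N$ and $r=N^{1/100}$, (6) therefore gives
$$\|P_Nu(t)\|_{L^2(|x|>r)}\lesssim N^{-s-1/7}.$$

Let $\tilde P_N$ be the smooth dyadic spectral cutoffs of $\sqrt{-\Delta_g}$. Modulo $O(N^{-\infty})$, they are semiclassical pseudodifferential operators supported in $|\xi|\sim N$. Hence $\|\tilde P_Nu\|_{H^1(|x|>2r)}\lesssim N^{-s+6/7}$.

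Apply (2) to $w=(1-\chi_{2r})\tilde P_Nu$, which satisfies
$$\Box_gw=-(1-\chi_{2r})\tilde P_N(u+Vu+\kappa u^3)+[\Delta_g,\chi_{2r}]\tilde P_Nu .$$
We obtain $\|\nabla\tilde P_Nu\|_2\lesssim N^{-s+6/7+1/50}$, so $u\in L^\infty_tH^{s+1/10}$. By induction, $u\in L^\infty_tH^s$ for all $s$.

**Step 4: decay of derivatives.** Let $e_j$ be the supremum of those $e$ for which $\sup_t\|\nabla^ju\|_{L^7(|x|>r)}=O(r^{-e})$. By (8), $e_0\ge15/14$. Interpolation with high derivatives gives $e_{j+1}\ge e_j$.

Suppose that $j$ is the first index with $e_j<15/14+j$. On a dyadic annulus of radius $r'$,
$$\|f_1f_2f_3\|_{7/6}\lesssim (r')^{9/7}\prod_i\|f_i\|_7.$$
By the Leibniz rule, the last term in (7), for $|\alpha|=j$, is then $O(r^{-e_j-6/7+\epsilon})$. Frequencies above $r^A$ are negligible by Step 3. So $e_j\ge\min(15/14+j,\ e_j+6/7)$, a contradiction.

The scaled Sobolev inequality now gives $|\nabla^ju|\lesssim\langle x\rangle^{-3/2-j+\epsilon}$. Time derivatives are controlled by the equation and the inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$. ∎

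## 4. A Carleman estimate that is uniform in time

We need a weighted estimate for one spherical harmonic. It must hold in $L^\infty_t$, so that products can be estimated, and it must gain a power of the angular momentum.

**Lemma 6.** Let $\nu=\ell+\frac12$ with $\ell\ge1$ an integer. Let $\Omega>0$ be continuous and piecewise $C^1$ on $(0,\infty)$, and put $\tau=r\Omega'/\Omega$. Assume that
$$\tfrac34\le\tau\le\nu,\qquad \frac{\nu^2-\tau(r)^2}{r^2}\ \text{ is nonincreasing}. \tag{9}$$
Let $v\in C_c^\infty(\mathbb R\times(0,\infty))$ take values in a Hilbert space, and put
$$f=\big(-(r\partial_r)^2+\nu^2+r^2(\partial_t^2+1)\big)v.$$
Then, with an absolute constant $C$,
$$\sup_{t,r}\Omega(r)|v(t,r)|\le C\nu^{-1/7}\int_0^\infty\Omega(\rho)\sup_t|f(t,\rho)|\,\frac{d\rho}\rho .$$

*Proof.* **Multipliers.** Let $\lambda$ be dual to $t$, and put $k=\sqrt{\lambda^2-1}\in[0,\infty)\cup i[0,1]$. For a multiplier $n(\lambda)$, let $\|n\|_{\mathcal M}$ be the $L^1$ norm of its convolution kernel. Then $\|n\|_{\mathcal M}^2\lesssim\|n\|_2\|n'\|_2$.

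The set where $|k|\sim k_0$ has length $\lesssim k_0^2/\langle k_0\rangle$, and $\partial_\lambda=\lambda k^{-2}\,k\partial_k$. Consequently, for $n$ supported in this set,
$$|n|\le A,\quad|k\partial_kn|\le AB\quad\Longrightarrow\quad\|n\|_{\mathcal M}\lesssim AB^{1/2}. \tag{10}$$
Likewise, a smooth cutoff to $|k|\lesssim k_0$ has bounded norm.

**Bessel functions.** Write $J=J_\nu$ and $H=H_\nu^{(1)}$, and set
$$E(x)=\exp\Big(-\int_x^\infty(\nu^2-y^2)_+^{1/2}\,\frac{dy}y\Big).$$
The uniform asymptotics in [13, Chapters 10–11] give, for $x>0$,
$$|J(x)|\lesssim\frac{E(x)}{(\nu+x)^{1/3}},\qquad|H(x)|\lesssim\frac{E(x)^{-1}}{(\nu+x)^{1/3}},\qquad I_\nu(x)K_\nu(x)\lesssim\frac1{\nu+x}.$$
Applying $x\partial_x$ to any of these Bessel functions costs at most a factor $C(\nu+x)$ in these bounds. Also, $x^{-\nu}I_\nu(x)$ is increasing.

**The kernel.** Let $r_<$ and $r_>$ be the smaller and larger of $r,\rho$. The radial operator has Green function
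$$G=\frac{i\pi}2J(kr_<)H(kr_>)=\frac1{2\nu}\Big(\frac{r_<}{r_>}\Big)^\nu a_\nu(kr_<)\,b_\nu(kr_>).$$
Here $a_\nu(z)=\Gamma(\nu+1)(2/z)^\nu J(z)$. Since $\nu$ is a half-integer, $b_\nu(z)$ is $e^{iz}$ times a polynomial whose $j$th coefficient has modulus at most $1/j!$. Both functions are entire, equal one at zero, and are bounded by $e^{2|z|}$.

Because $v$ has compact support,
$$\hat v(\lambda,r)=\int G\hat f\,\frac{d\rho}\rho,\qquad \int J(k\rho)\hat f\,\frac{d\rho}\rho=0.$$
For fixed $r$, we may therefore replace $G$ by
$$K=G-\frac{i\pi}2\vartheta(kr)H(kr)J(k\rho).$$
Put $x_*=\max\big(4,\sqrt{\nu^2-\tau(r)^2}\big)$. Choose $\vartheta=0$ for imaginary arguments and on $[0,x_*]$, and $\vartheta=1$ beyond $x_*(1+1/\nu)$, with $|x\vartheta'|\lesssim\nu$. It suffices to prove
$$\|K\|_{\mathcal M}\lesssim\nu^{-1/7}Z,\qquad Z=\Omega(\rho)/\Omega(r).$$
By (9), $Z\ge(\rho/r)^\nu$ if $\rho\le r$, and $Z\ge(\rho/r)^{3/4}$ if $\rho\ge r$.

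Let $x=|k|r_>$. On $x\le2$ we have $K=(2\nu)^{-1}(r_</r_>)^\nu(1+e)$, where $|e|+|k\partial_ke|\lesssim x$. Summing (10) dyadically for $e$, a smooth cutoff of $K$ to this region has norm $\lesssim Z/\nu$.

We claim that every dyadic piece with $x\gtrsim1$ has norm
$$\lesssim(\nu+x)^{-1/6}Z. \tag{11}$$
These bounds sum to $O(\nu^{-1/6}\log(2\nu)Z)$, which proves the lemma. In each of the following cases we apply (10) with $B\sim\nu+x$.

*Imaginary $k$.* Here $K=I_\nu(|k|r_<)K_\nu(|k|r_>)$. We may take $A\lesssim(r_</r_>)^\nu(\nu+x)^{-1}$, and (11) follows.

*Real $k$ and $\rho\le r$.* Here $K=\frac{i\pi}2(1-\vartheta(kr))J(k\rho)H(kr)$, so $x\lesssim\nu$ and
$$A\lesssim\nu^{-2/3}E(k\rho)/E(kr).$$
It is enough to show $E(k\rho)/E(kr)\lesssim Z$. The logarithmic derivative $s\partial_s\log E(ks)$ equals $(\nu^2-k^2s^2)_+^{1/2}$. If $k^2r^2\le\nu^2-\tau(r)^2$, then (9) shows that this is at least $\tau(s)$ for all $s\le r$. If $kr\le4$, it is at least $\tau(s)-ks$. In both cases, integration over $[\rho,r]$ gives the required bound. Finally, multiplying $k$ by at most $1+1/\nu$ changes $E$ by a bounded factor.

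*Real $k$ and $\rho\ge r$.* Since $E$ is increasing, the term $G$ has norm at most
$$C(\nu+kr)^{-1/3}(\nu+x)^{1/6}\lesssim(\rho/r)^{1/3}(\nu+x)^{-1/6}.$$
On the support of the other term, $k^2r^2\ge\nu^2-\tau(r)^2$. By (9), $(\nu^2-k^2s^2)_+^{1/2}\le\tau(s)$ for all $s\ge r$. Where $ks\ge\nu$, the difference is at least $3/4$. Hence
$$\frac{E(k\rho)}{E(kr)}\lesssim Z\Big(\frac{\nu+kr}{\nu+x}\Big)^{3/4}.$$
Multiplying by $(\nu+kr)^{-1/3}(\nu+x)^{1/6}$ gives (11). ∎

## 5. A cloud of scatterers forces radiation

### The cloud

For each sufficiently large integer $j$, put
$$R=2^j,\qquad m=\lceil e^{R^{3/2}}\rceil,\qquad d=m^{-1/1000},\qquad s=d/m,\qquad\gamma=m^{-17/5}.$$
We add the subscript $j$ when needed.

Take a cubical grid of mesh $d$. Choose one point in each cube contained in $\{R+d\le|x|\le2R-d\}$, obtaining a set $Z_j$ of at most $d^{-4}$ points. Choose them successively, so that the lines joining them to the origin make angles at least $d^4$ with one another. This is possible because the excluded volume at any stage is $O(d^{-4}R^3d^8)<d^3$. Every point of the shell $R\le|x|\le2R$ lies within $Cd$ of $Z_j$.

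Fix $0\le\eta\in C_c^\infty(B(0,1))$ with integral one, and define
$$c_j(x)=\gamma\sum_{z\in Z_j}\Big(\frac R{|z|}\Big)^ms^{-3}\eta\Big(\frac{x-z}s\Big).$$
The bumps have disjoint supports inside the shell. Since $(R/|z|)^m\le e^{-md/(2R)}$,
$$|\partial_x^\alpha c_j|\le C_\alpha e^{-\sqrt{m_j}}. \tag{12}$$
So $\sum c_j$ and $h=\sum c_j/m_j$ converge in $\mathcal S$, and decay faster than every exponential.

We say that $(g,V)$ has a *cloud end* if, outside some compact set,
$$(g,V)=\Big(\delta,\ \sum_jc_j\Big)\qquad\text{or}\qquad(g,V)=\big((1+h)^2\delta,\ 0\big).$$

Call a function of $(t,x)$ *rapid* if all its derivatives are bounded and it is $O(e^{-A|x|})$ for every $A$, uniformly in $t$. By interpolation, derivatives of rapid functions are rapid. Say that $u$ has *type $\Lambda$* if $(1-\chi(D_t))u$ is rapid for every $\chi\in C_c^\infty(\mathbb R)$ that equals one near $[-\Lambda,\Lambda]$.

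**Proposition 7.** If $(g,V)$ has a cloud end, every solution satisfying (5) has type $4$.

*Proof.* Fix a large $j$. Constants may depend on $u,g,V$, but not on $j$ unless indicated. Near infinity,
$$F=(\Box+1)u=-\kappa u^3+\sum_iS_i.$$
In the potential case, $S_i=-c_iu$. In the metric case, with $h_i=c_i/m_i$,
$$S_i=\operatorname{div}(h_i\nabla u)-\big((1+h_i)^3-1\big)(\partial_t^2u+u+\kappa u^3).$$
In either case, for $z\in Z_j$,
$$|\partial_x^\alpha S_j|\lesssim d^{-1}\gamma\,(R/|z|)^m s^{-3-|\alpha|}\quad\text{on }B(z,s). \tag{13}$$

**Step 1: weights.** Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$, and put
$$|f|_\ell(r)=\sup_t\|\Pi_\ell f(t,r\,\cdot)\|_{L^2(S^2)}.$$
Let $L=m^3$. For a real parameter $\mu\in[1,m]$, write $\ell'=\min(\ell,\mu)$. For $\ell\ge1$ define
$$q(r)=\max\Big(1,\frac{r(L+R)}{R(L+r)}\Big),\qquad\omega_\ell(r)=\frac{r^2}R\Big(1+\frac rL\Big)^{-3/4}q(r)^{\ell'-1},$$
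$$[f]_\ell=\int_0^\infty\omega_\ell\,|f|_\ell\;r\,dr,\qquad X(\mu)=\sup_{\ell\ge1,\ r>0}\ell^3\omega_\ell\,|u|_\ell .$$
By (5), and because $q$ is bounded, $X$ is finite and continuous in $\mu$.

The weight $\Omega=r^{-1/2}\omega_\ell$ satisfies (9). Indeed, for $r>R$,
$$\nu-\tau=(\ell-\ell')+\Big(\ell'-\frac14\Big)\frac r{r+L}.$$
For $r<R$, the same formula holds with $1$ in place of $\ell'$. On each interval, both $(\nu-\tau)/r^2$ and $\nu+\tau$ decrease. At $r=R$, any jump of $\tau$ is upward.

Apply Lemma 6 to $r^{1/2}\Pi_\ell u$, cut off smoothly in $r$ and $t$. Remove the time cutoff first. By (5), spatial cutoffs at $r\sim1/T$ and $r\sim T$ create errors whose $[\cdot]_\ell$ norms are $O_j(T^{-2})$ and $O_j(T^{-3/20})$. Letting $T\to\infty$ gives
$$\sup_r\omega_\ell|u|_\ell\lesssim\ell^{-1/7}[F]_\ell . \tag{14}$$

**Step 2: estimates for the source.** We treat four parts of $F$.

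*The interior.* By (5), $|F|_\ell\lesssim\ell^{-3}\langle r\rangle^{-21/5}$. We have $\omega_\ell\le r^2/R$ if $r\le R$ or $\mu=1$. Hence
$$\ell^3[1_{r\le R}F]_\ell\lesssim R^{-1},\qquad X(1)\lesssim R^{-1}.$$

*Later shells.* For $i>j$ we have $m\le m_i^{2/5}$, and $\omega_\ell\le(2R_i)^{m+2}$ on the $i$th shell. So (12) gives $\ell^3\sum_{i>j}[S_i]_\ell\lesssim R^{-1}$.

*The current shell.* On $B(z,s)$ we have $\omega_\ell\lesssim R(|z|/R)^m$. Use (13) and the bound $\|\Pi_\ell\|_{L^1\to L^2}\lesssim\ell^{1/2}$, either directly or after applying $\Delta_{S^2}^2$. Summing over $Z_j$,
$$[S_j]_\ell\lesssim d^{-5}\gamma\,\ell^{1/2}\min\Big(1,\Big(\frac R{s\ell}\Big)^4\Big).$$
Therefore
$$\ell^{3-1/7}[S_j]_\ell\lesssim d^{-5}\gamma\,(R/s)^{47/14}\le d^{-9}m^{-3/70}\le R^{-1}. \tag{15}$$

*The nonlinearity on $r>R$.* A product of harmonics of degrees $\ell_1\ge\ell_2\ge\ell_3$ contributes to degree $\ell$ only if $|\ell-\ell_1|\le\ell_2+\ell_3$. In that case $\ell_1\ge\ell/3$, and
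$$\omega_\ell\le\omega_{\ell_1}q^{\ell_2'}q^{\ell_3'}.$$
Estimate the first factor in $L^2(S^2)$ and the other two in $L^\infty(S^2)$, at a cost $\langle\ell_i\rangle^{1/2}$ each. Given $\ell_2$ and $\ell_3$, there are $O(\langle\ell_2\rangle\langle\ell_3\rangle)$ choices of $\ell_1$. Since $q/\omega_1\le2r^{-1}(1+r/L)^{-1/4}$ for $r>R$,
$$\ell^3\omega_\ell|u^3|_\ell\lesssim X\Big(\sum_{n\ge0}\langle n\rangle^{3/2}q^{n'}|u|_n\Big)^2\lesssim X\Big(r^{-7/5}+\frac X{r(1+r/L)^{1/4}}\Big)^2 .$$
Here the term $n=0$ was estimated by (5). Integrating, and adding the interior and the later shells,
$$\ell^3[F-S_j]_\ell\lesssim R^{-1}+\big(R^{-4/5}+X^2\log L\big)X. \tag{16}$$

By (14) and (15), $X$ is itself bounded by a constant times the right side of (16). We have $\log L\lesssim R^{3/2}$ and $X(1)\lesssim R^{-1}$. For large $j$, continuity in $\mu$ therefore gives $X(\mu)\lesssim R^{-1}$ on all of $[1,m]$. From now on take $\mu=m$. Then (16) yields
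$$[F-S_j]_m\lesssim m^{-3}. \tag{17}$$

**Step 3: the non-radiation identity.** Let $\nu=m+\frac12$. Fix a smooth dyadic partition $\sum_\Lambda\beta(\lambda/\Lambda)=1$ of $\mathbb R\setminus\{0\}$, with $\beta$ supported in $\frac12\le|\lambda|\le2$. For dyadic $4\le\Lambda\le1/d$, let $T_r$ be the time multiplier with symbol $\beta(\lambda/\Lambda)a_\nu(kr)$. Note that $k\ge1$ on its support.

By Poisson's formula, $a_\nu$ is the Fourier transform of the probability density $w(y)=C_\nu(1-y^2)_+^{m}$. This density has variance $1/(2\nu+2)$, and $\|(yw)'\|_1\le2$. Thus, for real $x$,
$$|a_\nu|+|xa_\nu'|\le3,\qquad|a_\nu-1|+|xa_\nu'|\lesssim x^2/m.$$
Since $|J_\nu|,|J_{\nu+1}|\le1$, we also have $|a_\nu|,|a_\nu'|\le(2\nu/x)^\nu$ for $x>0$.

By (10), $\|T_r\|_{\mathcal M}\lesssim1$ for all $r$, and $\|T_r\|_{\mathcal M}\lesssim m^{1/2}(2\nu/r)^m$ for $r\ge m^2$. Using $L=m^3$, we obtain
$$\|T_r\|_{\mathcal M}\lesssim(1+r/L)^{-m},\qquad\|T_r-\beta(D_t/\Lambda)\|_{\mathcal M}\lesssim\Lambda^2r^2/m. \tag{18}$$

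For $z\in Z_j$, let $\theta$ be the angle between $x$ and $z$. Define the harmonic polynomial
$$\psi_z(x)=(|x|/R)^m\,\mathsf P_m(\cos\theta),$$
where $\mathsf P_m$ is the Legendre polynomial. The norm of $\mathsf P_m(\cos\theta)$ in $L^2(S^2)$ is $O(m^{-1/2})$. By (18), $r(r/R)^m\|T_r\|_{\mathcal M}\lesssim\omega_m(r)$. Hence
$$\Big|\int\psi_z(x)\,(T_{|x|}f)(t,x)\,dx\Big|\lesssim m^{-1/2}[f]_m. \tag{19}$$

The function $\psi_z(x)a_\nu(k|x|)$ solves $(\Delta+k^2)\psi=0$. So the integral in (19) vanishes for $f=(\Box+1)v$ whenever $v\in C_c^\infty$. Removing cutoffs as in Step 1, it also vanishes for $f=F$. By (17),
$$\Big|\int\psi_z\,T_{|x|}S_j\,dx\Big|\lesssim m^{-7/2}\le\gamma d. \tag{20}$$

**Step 4: reading off one scatterer.** By (13), $\int|\psi_z|\sup_t|S_j|\,dx\lesssim d^{-5}\gamma$. So (18) allows us to replace $T_{|x|}$ by $\beta(D_t/\Lambda)$ in (20).

Take $z$ along the third axis. Laplace's formula reads
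$$\psi_z(x)=\frac{R^{-m}}{2\pi}\int_0^{2\pi}(x_3+ix_1\cos\varphi+ix_2\sin\varphi)^m\,d\varphi .$$
It gives, for $n=0,1,2$,
$$|\nabla^n\psi_z|\lesssim(m/|x|)^n(|x|/R)^m\langle\sqrt m\sin\theta\rangle^{-1}.$$
Since $ms=d$, on $B(z,s)$ we have
$$(R/|z|)^m\psi_z=1+O(d),\qquad m^{-1}(R/|z|)^m\nabla\psi_z=\frac z{|z|^2}+O(d).$$
On any other ball $B(z',s)$, the corresponding quantities, normalized by $(R/|z'|)^m$, are $O(m^{-1/2}d^{-4})$ by the angular separation. Their sum over $z'$ is $O(d)$.

In the potential case, (20) now gives
$$|\beta(D_t/\Lambda)u(t,z)|\lesssim d.$$
In the metric case, integrate the divergence term by parts. The remaining part of $S_j$ contributes $O(\gamma d^{-4}/m)$. We obtain
$$|\beta(D_t/\Lambda)\partial_ru(t,z)|\lesssim Rd.$$

Sum over $4\le\Lambda\le1/d$. By (5), the frequencies above $1/d$ contribute $O(d)$, and so does passing from $Z_j$ to any point of the shell. Thus $\sum_{\Lambda\ge4}\beta(D_t/\Lambda)u$, or its radial derivative in the metric case, is $O(d^{1/2})$ on the $j$th shell.

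This holds for all large $j$, so that function is $O(e^{-c|x|^{3/2}})$ for some $c>0$. In the metric case, integrate radially from infinity. In both cases $u$ has type $4$. ∎

## 6. From bounded type to stationarity

**Proposition 8.** If $g\in\mathcal G$ and $(g,V)$ has a cloud end, every localized solution is stationary.

*Proof.* By Propositions 5 and 7, $u$ has type $4$.

**Step 1: $u$ has type $\Lambda$ for every $\Lambda>0$.** Suppose $u$ has type $\Lambda$. Then so does $u^3=-\kappa(\Box_g+1+V)u$. Choose $\chi$ equal to one near $[-\Lambda,\Lambda]$ and supported in $|\lambda|\le6\Lambda/5$. Put $p=\chi(D_t)u$.

The function $e=p^3-\chi(D_t)(u^3)$ is rapid, and has time spectrum in $|\lambda|\le18\Lambda/5$. Bernstein's inequality for entire functions of exponential type gives
$$|p(t+iy,x)|^3\le Ce^{6\Lambda|y|/5}+\|e(\cdot,x)\|_\infty\, e^{18\Lambda|y|/5}.$$
For any $A$ and $|y|=A|x|$, it follows that $|p(t+iy,x)|\le C_Ae^{2\Lambda|y|/5}$.

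Let $\beta\in C_c^\infty((\Lambda/2,\infty))$ and $y=A|x|$. Then
$$\beta(D_t)p=\beta(D_t)e^{-yD_t}\big[p(\cdot-iy,x)\big],\qquad\|\beta(\lambda)e^{-y\lambda}\|_{\mathcal M}\lesssim\langle y\rangle e^{-\Lambda y/2}.$$
Since $2/5<1/2$ and $A$ is arbitrary, $\beta(D_t)p$ is rapid. Negative frequencies are treated in the same way. So $u$ has type $\Lambda/2$, and we iterate.

**Step 2: exponential decay.** Fix $\chi\in C_c^\infty$ equal to one near zero. Put $p=\chi(D_t/\epsilon)u$ and $M(x)=\sup_t|p(t,x)|$. Then $u-p$ is rapid, and $|\partial_t^2p|\le C\epsilon^2M$. The linear part of $F$ is rapid, and $u\to0$ uniformly at spatial infinity. For small $\epsilon$, the equation therefore gives
$$|(1-\Delta)p|\le M/20+Ce^{-3|x|/4}.$$
The fundamental solution $Y=e^{-|x|}/(4\pi|x|)$ satisfies $\int Y=1$ and $\int Ye^{3|x|/4}=16$. Iterating the inequality $M\le Y*M/20+Ce^{-3|x|/4}$ gives $M\lesssim e^{-3|x|/4}$.

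Consequently $v=\partial_tu$ and $W=V+3\kappa u^2$ satisfy, with $r=|x|$,
$$(\Box_g+1+W)v=0,\qquad|v|\lesssim e^{-3r/4},\qquad|W|\lesssim e^{-3r/2}. \tag{21}$$

**Step 3: an exterior Carleman estimate.** Let $\Theta=(r^2+(t-t_0)^2)^{-1/2}$. We claim that there is $R_1$ such that, for all $\alpha\ge2$, all $t_0$, and all rapid $f$ supported in $r\ge R_1$,
$$\alpha^3\int\Theta^2r^{-1}e^{2\alpha r}|f|^2\lesssim\int\Theta^2e^{2\alpha r}|(\Box_g+1)f|^2. \tag{22}$$
In this step, integrals are over space-time, and gradients and volumes refer to $g$. We may take $f$ real.

Write $e^{\alpha r}(\Box_g+1)e^{-\alpha r}=P+\alpha B$, where
$$P=\Box_g+1-\alpha^2|\nabla r|^2,\qquad B=2\nabla r\cdot\nabla+\Delta_gr.$$
We have $\nabla^2r=r^{-1}(g-dr^2)+O(r^{-2})$. Integration by parts gives
$$2\langle Pw,Bw\rangle=4\int\nabla^2r(\nabla w,\nabla w)+O\Big(\alpha^2\int r^{-2}w^2\Big).$$
The term $\alpha^2\|Bw\|^2$ controls the missing radial derivative. Thus, for large $R_1$,
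$$\|(P+\alpha B)w\|^2\ge\|Pw\|^2+3\alpha\int r^{-1}|\nabla w|^2-C\alpha^3\int r^{-2}w^2 .$$
Next,
$$\langle Pw,w/r\rangle=\int r^{-1}\big(|\nabla w|^2-|\partial_tw|^2-(\alpha^2-1)w^2\big)+O\Big(\alpha^2\int r^{-2}w^2\Big).$$
Multiply this identity by $\alpha$, apply Cauchy–Schwarz, and combine it with the previous inequality. After enlarging $R_1$,
$$\alpha\int r^{-1}\big(|\partial w|^2+\alpha^2w^2\big)\lesssim\|(P+\alpha B)w\|^2.$$
Take $w=e^{\alpha r}\Theta f$. Commuting $\Box_g$ with $\Theta$ produces terms of size $O(r^{-1})(|\partial w|+\alpha|w|)$. They are absorbed for large $R_1$, which proves (22).

**Step 4: $v$ vanishes near infinity.** Let $\zeta(r)$ be a smooth cutoff that vanishes for $r\le R_1$ and equals one for $r\ge R_1+1$. By Step 1, $v_\epsilon=(1-\chi(D_t/\epsilon))v$ is rapid. Because $v$ is the time derivative of a bounded function, $v_\epsilon\to v$ uniformly as $\epsilon\to0$.

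Suppose $|v|\lesssim e^{-ar}$ with $a\ge3/4$. By (21), $(\Box_g+1)v_\epsilon=O(e^{-(a+3/2)r})$ uniformly in $\epsilon$. Apply (22) to $\zeta v_\epsilon$ with $\alpha=a+5/4$. The right side is bounded uniformly in $\epsilon$ and $t_0$. Let $\epsilon\to0$ and interpolate with the bounded derivatives of $v$. This gives $|v|\lesssim e^{-(a+1)r}$. By induction, $v$ is rapid.

Now apply (22) to $\zeta v$. For large $\alpha$, the term $W\zeta v$ is absorbed. The commutator with $\zeta$ is supported in $r\le R_1+1$. Letting $\alpha\to\infty$ shows that $v=0$ for $r>R_1+1$.

**Step 5: $v$ vanishes everywhere.** Put
$$b_n=\frac1{n!}\sup_t\big(\|\partial_t^{n+1}u\|_2+\|\partial_t^nu\|_{H^1}\big).$$
For $n\ge1$, the function $\partial_t^nu$ is supported in a fixed ball, so (2) applies to it. Estimate $u^2\partial_t^nu$ using $u\in L^\infty$, and the other cubic terms using $H^1\subset L^6$. This gives
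$$b_n\le Cb_{n-1}+C\sum_{\substack{n_1+n_2+n_3=n\\ n_i<n}}b_{n_1}b_{n_2}b_{n_3}.$$
Hence $\sum_{n\ge1}b_nz^n$ is majorized by the power series solution of
$$\mathcal B=Cz(b_0+\mathcal B)+C(3b_0\mathcal B^2+\mathcal B^3),\qquad \mathcal B(0)=0.$$
That series converges near zero, by the implicit function theorem. So $u$ is holomorphic in a strip $|\operatorname{Im}t|<c$ with values in $H^1$. By the equation and elliptic regularity, the same holds with values in every $H^n$. Thus (D) applies to (21).

If $v\not\equiv0$, maximize $|x|^2-\epsilon t^2$ over its support. As $\epsilon\to0$, the value of $|x|$ at a maximum point stays bounded below, while $\epsilon|t|=O(\sqrt\epsilon)$. For small $\epsilon$, the level surface through that point is therefore non-characteristic. Since $v$ vanishes on one side of it, this contradicts (D). ∎

## 7. Proofs of the theorems

### Proof of Theorem 3

A global solution is localized if and only if
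$$\mathcal N(u):=\sup_t\Big(\|\vec u\|_{\mathcal E}+\|\langle x\rangle^{1/2}\nabla u\|_2+\|\langle x\rangle^{1/2}\nabla\partial_tu\|_2\Big)<\infty .$$
One direction is Proposition 5. Conversely, suppose $\mathcal N(u)<\infty$. The exterior Sobolev inequality gives uniform smallness at infinity in $L^6$, hence in $L^4$. The weighted bounds and the dispersion of free waves show that $\langle U(t),e^{it\langle D\rangle}\operatorname{div}\Phi\rangle\to0$ for every Schwartz vector field $\Phi$. Such divergences are dense in $L^2$, so $u$ is non-radiating.

In either family of coefficients, let $\mathcal C_n$ be the set of those that admit a global solution with
$$\mathcal N(u)\le n,\qquad\sup_{|t|\le n}\|u(t)-u(0)\|_{L^2(|x|\le n)}\ge1/n.$$
By the compactness described in Section 2, $\mathcal C_n$ is closed. The complement of $\bigcup_n\mathcal C_n$ is therefore a $G_\delta$ set. It consists exactly of the coefficients for which all localized solutions are stationary.

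By Proposition 8, this set contains all coefficients with a cloud end. These are dense. Indeed, first approximate $V$ by $V_0\in C_c^\infty$, or $g$ by a metric $g_0$ that is Euclidean outside a compact set. Then take
$$V_0+\sum_{j\ge J}c_j\qquad\text{or}\qquad\Big(1+\sum_{j\ge J}c_j/m_j\Big)^2g_0,$$
and let $J\to\infty$. The approximating metrics are non-trapping because $\mathcal G$ is open. ∎

### A common consequence

Let $\kappa=1$, and let the coefficients belong to the set in Theorem 3. By Lemma 4, every sequence $t_n\to+\infty$ has a subsequence along which $\vec u(t_n)\rightharpoonup(Q,0)$, with $Q$ stationary. By the same lemma, translates of $u(t_n)$ to spatial infinity tend weakly to zero. So (3) gives
$$\|u(t_n)-Q\|_p\to0\qquad(2<p<6). \tag{23}$$
Negative times follow by time reversal.

### Proof of Theorem 1

When $V=0$, multiplying the stationary equation by $Q$ shows that $Q=0$. So (23) gives $\|u(t)\|_4\to0$. On $I=[T,T']$, Hölder's inequality gives
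$$\|u^3\|_{L^1_IL^2}\le\|u\|_{L^\infty_IL^4}^{1/2}\,\|u\|_{L^{5/2}_IL^{20/3}}^{5/2}.$$
For large $T$, (B) and a continuity argument bound $\|u\|_{L^{5/2}_IL^{20/3}}$ independently of $T'$. Hence $u^3\in L^1([T,\infty);L^2)$. The Duhamel integral for $\Box_g+1$ then converges in $\mathcal E$, which proves scattering. ∎

### Proof of Theorem 2

We first show that, for $V$ in an open dense set, every stationary solution $Q$ is nondegenerate. This means that $-\Delta_g+1+V+3Q^2$ is invertible.

Stationary solutions are bounded in $H^1$, as one sees by multiplying the equation by $Q$. Suppose $V_n\to V$, and that corresponding stationary solutions satisfy $Q_n\rightharpoonup Q$. Subtract the equations and test against $Q_n-Q$. The cube is monotone and multiplication by $V$ is compact from $H^1$ to $L^2$, so $Q_n\to Q$ in $H^1$. Thus the set of stationary solutions is compact, and nondegeneracy of all of them is an open condition on $V$.

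For density, first add a small multiple of $e^{-|x|^2}$ to $V$ to make the zero solution nondegenerate. The nonzero stationary solutions then form a compact set. At each of them, the map
$$(Q,\varphi)\mapsto(-\Delta_g+1+V+\varphi)Q+Q^3,\qquad\varphi\in C_c^\infty,$$
has surjective derivative onto $H^{-1}$. Indeed, an element of the cokernel solves the linearized equation and vanishes on the open set $\{Q\ne0\}$. It is therefore zero, by elliptic unique continuation.

By compactness, one finite-dimensional space of functions $\varphi$ gives surjectivity at all these solutions, and also at the nonzero solutions for small $\varphi$. Sard's theorem, applied to the projection of the solution manifold onto this space, gives arbitrarily small $\varphi$ for which all stationary solutions are nondegenerate.

Intersect this open dense set with the set in Theorem 3. For such $V$, the set of stationary solutions is compact and discrete, hence finite. By (23), the $L^4$ distance from $u(t)$ to this finite set tends to zero. Since $u$ is continuous in $L^4$, it converges to a single element $Q_+$ as $t\to+\infty$, and likewise to some $Q_-$ as $t\to-\infty$. The remaining assertions follow from the subsequential convergence established above. ∎
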